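\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage[english]{babel}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def\EE{\mathbb{E}}
\def\bE{\mathbf{E}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\C{\mathcal{C}}
\def\F{\mathcal{F}}
\def\M{\mathcal{M}}
\def\Q{\mathcal{Q}}
\def\LL{\mathcal{L}}
\def\SHF{\mathscr{Z}}
\def\eps{\varepsilon}

\begin{document}

\title{The planar parabolic Anderson model with correlated noise:
convergence in law to the critical stochastic heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the heat equation on the plane with a linear multiplicative
Gaussian noise, white in time and with spatial covariance $Q_n$. We
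assume that $\min(1,|x|^2)\,Q_n(x)$ tends to zero uniformly; the
covariances may be unbounded, non-integrable and of variable sign. We
prove that the limit in law of the solutions is determined by the limit
of the top of the spectrum of $\Delta+Q_n$. If the latter is positive
and finite, the solutions converge to the critical stochastic heat flow.
This identifies the critical limit for correlations of order
$|x|^{-2}(\log|x|)^a$, and for the isotropic fractional noise, without
any mollification, as its index $H$ decreases to $\frac12$. The proof
combines a spectral coupling of the noises with moment estimates that
are uniform in the covariance.
\end{abstract}

\medskip

\noindent {\em MSC 2020:} 60H15; 60B10; 82D60

\smallskip

\noindent {\em Keywords:} stochastic heat flow; fractional noise;
long-range correlations; weak convergence; universality


\section{Introduction}

The object of this article is the two-dimensional Parabolic Anderson
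Model
\begin{equation}
\left\{\begin{array}{l}
\displaystyle \frac{\partial u}{\partial t}(t,x)=\frac12\,\Delta u(t,x)
+u(t,x)\dot W^Q(t,x),\quad t>s,\ x\in\R^2,\\[2ex]
u(s,x)=f(x),\quad x\in\R^2.
\end{array}\right. \label{pam}\tag{PAM}
\end{equation}
Here $W^Q$ is a centered Gaussian noise such that, for
$\varphi,\psi\in\C_0^\infty(\R_+\times\R^2)$,
\[
\EE\left[W^Q(\varphi)W^Q(\psi)\right]=\int_0^\infty\int_{\R^2}
\F\varphi(t,\cdot)(\xi)\,\overline{\F\psi(t,\cdot)(\xi)}\,q(\xi)\,d\xi dt,
\]
where $\F\varphi(\xi)=\int e^{-i\xi\cdot x}\varphi(x)dx$ and the
spectral density $q$ is even, non-negative and tempered. The spatial
covariance is $Q=\F q$, and any coupling constant is included in it. We
call $Q$ {\it admissible} if it is a function and, for some $C>0$ and
$\alpha\in[0,2)$ which may depend on $Q$,
\begin{equation}\label{eq:adm}
|Q(x)|\le C\left(1+|x|^{-\alpha}\right),\quad x\neq0.
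\end{equation}

Equation \eqref{pam} is understood in the It\^o sense, through its
Wiener chaos expansion (see Section \ref{sec:solution}). Fix $T>0$, set
$\T=\{(s,t):0\le s\le t\le T\}$, and let $\M$ be the space of
non-negative Radon measures on $\R^2\times\R^2$ with the vague topology.
The solutions define random measures $Z^Q=\{Z^Q_{s,t},\,(s,t)\in\T\}$ by
\[
Z^Q_{s,t}(f,g):=\int f(x)g(y)\,Z^Q_{s,t}(dx,dy)=\int_{\R^2}u(t,y)g(y)\,dy.
\]

White noise, $Q=\delta_0$, is critical on the plane. If it is mollified
and its intensity is tuned in a narrow window, then $Z^Q$ converges to
the {\it critical stochastic heat flow} $\SHF^\theta$, where
$\theta\in\R$ is the position inside the window. This process was
constructed by Caravenna, Sun and Zygouras \cite{CSZ} as a limit of
directed polymers, and the convergence of the mollified equation is due
to Tsai \cite{Tsai}, whose parametrization we follow (see Section
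\ref{sec:shf}).

We address the question of which other noises lead to this limit. The
answer will be given in terms of the two quantities
\[
\lambda(Q):=\sup_{\phi\in\C_0^\infty(\R^2),\ \|\phi\|_2=1}
\int_{\R^2}\left(Q\phi^2-|\nabla\phi|^2\right)dx,\qquad
\eta(Q):=\sup_{x\ne0}\ \min(1,|x|^2)\,|Q(x)|.
\]
The first one is the top of the spectrum of $\Delta+Q$. Our main result
reads as follows.

\begin{theorem}\label{thm:main}
Let $\{Q_n,\,n\ge1\}$ be admissible covariances such that
$\eta(Q_n)\to0$ and $\lambda(Q_n)\to\lambda\in[0,\infty]$.
\begin{itemize}\itemsep0cm
\item[(a)] If $\lambda=e^\theta$, with $\theta\in\R$, then $Z^{Q_n}$
converges to $\SHF^\theta$ in law in the space $\C(\T;\M)$.
\item[(b)] If $\lambda=0$, then $Z^{Q_n}$ converges in the same sense to
the deterministic heat flow.
\item[(c)] If $\lambda=\infty$, then $Z^{Q_n}_{s,t}\to0$ in probability
in $\M$, for all $s<t$.
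\end{itemize}
\end{theorem}

Since $[0,\infty]$ is compact, the theorem describes all the possible
limits under the condition $\eta(Q_n)\to0$. The functions $Q_n$ need not
be integrable, bounded, radial or non-negative, and they need not be
rescalings of a single function.

Our first application concerns the noise $W^H$ with spectral density
$(2\pi)^{-2}|\xi|^{1-2H}$. It is white if $H=\frac12$, and for
$H\in(\frac12,1)$ equation \eqref{pam} has a random field solution
\cite{Dalang}. We write $j_\nu$ for the first positive zero of the
Bessel function $J_\nu$.

\begin{corollary}\label{cor:frac}
For $H\in(\frac12,1)$, let $Z^H$ be the flow driven by $\beta_HW^H$,
where $\beta_H$ is bounded and
\[
\beta_H^2=\pi j_0^2\,\left(H-\tfrac12\right)\,e^{\theta_H(H-\frac12)}.
\]
If $\theta_H\to\theta\in\R$ as $H\downarrow\frac12$, then $Z^H$
converges to $\SHF^\theta$ in law in $\C(\T;\M)$. If
$\theta_H\to-\infty$ (resp. $+\infty$), then conclusion (b) (resp. (c))
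of Theorem \ref{thm:main} holds.
\end{corollary}

Thus, the stochastic heat flow can be reached by moving the index of the
noise, with no cut-off at small scales. The second application deals
with the large scale behaviour of a fixed covariance.

\begin{corollary}\label{cor:fixed}
Let $h\not\equiv0$ be a real, continuous and positive definite function
on $\R^2$. Assume that, as $|x|\to\infty$, either
\[
\text{(i)}\ \ h(x)=O(|x|^{-2}),\qquad\text{or}\qquad
\text{(ii)}\ \ h(x)\sim|x|^{-2}(\log|x|)^a,\ \text{ with }a>-1.
\]
Let $\theta\in\R$. For each $\eps>0$, there is a unique $\beta_\eps>0$
such that $\lambda(\beta_\eps^2h)=e^\theta\eps^2$. The flow with
covariance $\beta_\eps^2\eps^{-2}h(\cdot/\eps)$ converges to
$\SHF^\theta$ in law in $\C(\T;\M)$, as $\eps\to0$. In case (ii),
\begin{equation}\label{eq:betac}
\lim_{\eps\to0}\beta_\eps\,|\log\eps|^{\frac{a+2}{2}}
=\frac{a+2}{2}\;j_{-1/(a+2)}.
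\end{equation}
\end{corollary}

The correlations in (ii) lie on the borderline $|x|^{-2}$ singled out by
Lacoin \cite{Lacoin}. For lattice polymers with such correlations,
Cosco, Cottini and Donadini \cite{CCD} found a phase transition, with
log-normal fluctuations below the critical point. Berger and Cottini
\cite{BC} have studied the free energy and the transition further, and
Castillo and Dunlap \cite{CD} have considered semilinear equations on
the plane with critical long-range correlations. As far as we know, the
scaling limit at the critical point was open. Corollary \ref{cor:fixed}
determines it for the linear equation in the continuum. Case (i)
includes covariances with $\int h=0$, such as those of derivatives of a
mollified white noise.

Our question is related to the work of Giordano, Jolis and Quer-Sardanyons
\cite{GJQ} on continuity in law with respect to the Hurst index in
dimension one. They build all their noises from a single Gaussian
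measure in the frequency variable. Then, by means of estimates that are
uniform in the index, they obtain tightness and reduce the
identification of the limit to finitely many terms of the chaos
expansion. We use this argument as it stands in order to deal with
unbounded covariances (Proposition \ref{prop:approx}). For the limit
$n\to\infty$ it does not apply, because at criticality the variance
escapes to chaoses of diverging order. The spectral coupling lets us
switch from one spectral density to another at any given time, and we
work with finitely many time intervals instead of finitely many chaoses.
The intervals are exchanged one at a time by Lindeberg's method. This
method was brought to the stochastic heat flow in \cite{CSZ}, and its
use on time intervals is taken from the uniqueness proof in \cite{Tsai}.

Three estimates make the method work for general covariances:
\begin{itemize}\itemsep0cm
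\item[(i)] A pointwise bound for the correlation functions of any order,
which depends on $Q$ only through $\lambda(Q)$ and $\eta(Q)$
(Proposition \ref{prop:moments}). It follows from an explicit
supersolution of the moment equation, and it is the main new ingredient.
\item[(ii)] A uniform bound for the effect of the noise in a short time
interval, valid for rough random test functions (Proposition
\ref{prop:increment}).
\item[(iii)] The convergence in operator norm of the semigroup which
governs the second moments, to a limit that depends only on $\lambda$
(Lemma \ref{lem:twobody}).
\end{itemize}
In particular, we never need to compute the limit of a moment of order
higher than two.

Let us comment on other related work. The critical window for mollified
white noise was found by Bertini and Cancrini \cite{BeCa}, using the
point interactions described in \cite{AGHH}. Higher moments were
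obtained in \cite{CSZmom,GQT} by expansions over successive pair
interactions. Further convergence and universality results have recently
appeared in \cite{Sur,DHP}. We are not aware of any that covers
non-integrable or unbounded covariances. Our supersolution starts from a
product of two-particle functions, an ansatz which goes back to Jastrow
\cite{Jastrow} and is related to many-particle Hardy inequalities
\cite{HOLT}. In dimension at least three, the covariance $|x|^{-2}$
leads to different phenomena, for which we refer to \cite{MT,DHL}. We do
not treat lattice models, nor covariances which are singular away from
the origin, such as that of the fractional Brownian sheet noise. Part
(c) of Theorem \ref{thm:main} is deduced from part (a) and the known
extinction of $\SHF^\theta$ as $\theta\to\infty$.

Section \ref{sec:prel} contains the construction of the noises and of
the solutions, together with the two facts on $\SHF^\theta$ that we will
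quote. Tightness is established in Section \ref{sec:tight}. In Section
\ref{sec:limit} we identify the limit and prove Theorem \ref{thm:main},
and in Section \ref{sec:windows} we derive the two corollaries. Two
lemmas on Schr\"odinger equations and a tightness criterion are left to
the Appendix.


\section{Preliminaries}
\label{sec:prel}

We denote by $P_t$ the semigroup generated by $\frac12\Delta$ on $\R^2$,
by $p_t$ its kernel, and by $\langle\cdot,\cdot\rangle$ the inner
product for the Lebesgue measure. We will use the elementary bounds
\begin{equation}\label{eq:heat}
P_t\left(|\cdot|^{-\alpha}\right)\le C_\alpha|\cdot|^{-\alpha}\quad
(0\le\alpha<2),\qquad |\nabla p_t|\le Ct^{-1/2}p_{2t}.
\end{equation}
For admissible $Q$, the number $\lambda(Q)$ is finite, because
$|x|^{-\alpha}$ is form bounded with respect to $-\Delta$ with relative
bound zero. It is non-negative, as one sees by testing with wide
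centered Gaussians $\phi$, for which $\int Q\phi^2\ge0$. Moreover,
\begin{equation}\label{eq:scaling}
\lambda\left(r^2Q(r\,\cdot)\right)=r^2\lambda(Q),\quad r>0.
\end{equation}

We fix a countable set $\mathcal D$ of non-negative functions in
$\C_0^\infty(\R^2)$, rich enough for the map
$m\mapsto(m(f\otimes g))_{f,g\in\mathcal D}$ to be a homeomorphism from
$\M$ onto a closed subset of $\R^{\mathcal D\times\mathcal D}$. Then,
tightness in $\C(\T;\M)$ can be checked on each coordinate separately.

\subsection{Spectral representation of $W^Q$}
\label{sec:spectral}

Let $\tilde W$ be an isonormal Gaussian process on the real Hilbert
space of functions $k\in L^2(\R_+\times\R^2;\mathbb C)$ such that
$k(t,-\xi)=\overline{k(t,\xi)}$. Following \cite{GJQ}, we realize all
the noises at once by setting
\begin{equation}\label{eq:spectral}
W^Q(\varphi):=\tilde W\left(\F\varphi(t,\cdot)(\xi)\sqrt{q(\xi)}\right).
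\end{equation}
The same formula makes sense if $q$ is a piecewise constant function of
time. The restrictions of $\tilde W$ to disjoint time intervals are
independent. Multiple Wiener integrals with respect to $\tilde W$ are
denoted by $\tilde I_m$.

\subsection{The solution and its smooth approximations}
\label{sec:solution}

Let $B$ be a planar Brownian motion, which under $\bE_{s,x}$ starts from
$x$ at time $s$. For $f,g\in\C_0^\infty(\R^2)$, iterating the mild form
of \eqref{pam} leads to
\begin{equation}\label{eq:chaos}
Z^Q_{s,t}(f,g)=\sum_{m\ge0}\tilde I_m\Big(k_m\prod_{j=1}^m\sqrt{q(\xi_j)}\Big),
\end{equation}
where the kernels
\[
k_m(t_1,\xi_1,\dots,t_m,\xi_m)=1_{\{s<t_1<\dots<t_m<t\}}\int_{\R^2}f(x)\,
\bE_{s,x}\Big[e^{-i\sum_j\xi_j\cdot B_{t_j}}g(B_t)\Big]dx
\]
do not depend on $Q$.

We say that $Q$ is {\it smooth} if $q$ has finite moments of all orders.
In this case, the sum of \eqref{eq:chaos} is given by the Feynman--Kac
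formula $Z^Q_{s,t}(f,g)=\langle f,v(s)\rangle$, with
\[
v(r,x)=\bE_{r,x}\Big[\exp\Big(\tilde W\big(1_{[r,t]}(r')e^{-i\xi\cdot B_{r'}}
\sqrt{q(\xi)}\big)-\tfrac12Q(0)(t-r)\Big)g(B_t)\Big].
\]
We list some standard consequences. The measure $Z^Q_{s,t}$ is
non-negative, and $Z^Q_{s,t}(f,g)=\langle u(r),v(r)\rangle$ for any
$r\in[s,t]$. Here $u(r)$ and $v(r)$ depend on the noise in $[s,r]$ and
$[r,t]$, respectively. Reversing time exchanges their roles, so that
$v(t-\cdot)$ has the law of the solution started from $g$ at time $0$.
If $s=0$, the correlation functions are given by
\begin{equation}\label{eq:FK}
\EE\Big[\prod_{i=1}^ku(t,x_i)\Big]
=\bE\Big[\exp\Big(\sum_{i<j}\int_0^tQ(B^i_r-B^j_r)\,dr\Big)
\prod_{i=1}^kf(B^i_t)\Big],
\end{equation}
where the $B^i$ are independent and start from the points $x_i$. The
generator of this Feynman--Kac semigroup on $\R^{2k}$ is
\[
\LL_k=\frac12\Delta+\sum_{i<j}Q(x_i-x_j).
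\]
Finally, if $K^Q_t:=e^{t\LL_2}$, then for $f_i,g_i\in L^2(\R^2)$,
\begin{equation}\label{eq:second}
\EE\left[Z^Q_{s,t}(f_1,g_1)Z^Q_{s,t}(f_2,g_2)\right]
=\left\langle f_1\otimes f_2,K^Q_{t-s}(g_1\otimes g_2)\right\rangle.
\end{equation}
In the coordinates $x_1-x_2$ and $\frac12(x_1+x_2)$, we have
$K^Q_t=e^{t(\Delta+Q)}\otimes e^{t\Delta/4}$. Hence, the norm of $K_t^Q$
in $L^2(\R^4)$ is $e^{t\lambda(Q)}$.

The next result reduces admissible covariances to smooth ones.

\begin{proposition}\label{prop:approx}
Let $Q$ be admissible and set $Q_\sigma=P_\sigma Q$, for $\sigma>0$.
Then $Q_\sigma$ is smooth and, as $\sigma\to0$:
\begin{itemize}\itemsep0cm
\item[(i)] $\lambda(Q_\sigma)\le\lambda(Q)$,
$\lambda(Q_\sigma)\to\lambda(Q)$ and
$\limsup\eta(Q_\sigma)\le\eta(Q)$.
\item[(ii)] The series \eqref{eq:chaos} converges in $L^2(\Omega)$, and
$Z^{Q_\sigma}_{s,t}(f,g)\to Z^Q_{s,t}(f,g)$ in $L^2(\Omega)$.
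\end{itemize}
In particular, \eqref{eq:chaos} defines a random element $Z^Q_{s,t}$ of
$\M$.
\end{proposition}

\begin{proof}
The spectral density of $Q_\sigma$ is $q_\sigma=e^{-\sigma|\xi|^2/2}q$,
which has all moments. The functional $\lambda$ is convex and invariant
under translations, and $Q_\sigma$ is an average of translates of $Q$.
Thus $\lambda(Q_\sigma)\le\lambda(Q)$. Testing with a fixed $\phi$, we
get $\liminf\lambda(Q_\sigma)\ge\lambda(Q)$.

By \eqref{eq:heat}, the functions $Q_\sigma$ satisfy \eqref{eq:adm}
uniformly in $\sigma$. So $\sup_{|x|\le r}|x|^2|Q_\sigma(x)|$ tends to
zero with $r$, uniformly in $\sigma$. Let $|x|\ge r$ and $c\in(0,1)$. In
$\int p_\sigma(y)|Q(x-y)|dy$, the region $|y|\le cr$ contributes at most
$(1-c)^{-2}\eta(Q)\max(1,|x|^{-2})$. By \eqref{eq:adm}, the contribution
of its complement vanishes as $\sigma\to0$, uniformly in $x$. Letting
$\sigma$, and then $c$ and $r$, tend to zero, we obtain (i).

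As for (ii), the orthogonality of the chaoses and \eqref{eq:second}
yield
\[
\sum_{m\ge0}\int|k_m|^2\prod_{j=1}^mq_\sigma(\xi_j)\,d\xi_jdt_j
=\EE\left[Z^{Q_\sigma}_{s,t}(f,g)^2\right]
\le e^{T\lambda(Q)}\|f\|_2^2\|g\|_2^2.
\]
By monotone convergence, the same bound holds with $q$ in place of
$q_\sigma$. Hence \eqref{eq:chaos} converges and, since $q_\sigma\le q$,
the tails of the series are small uniformly in $\sigma$. All the series
are built on the same $\tilde W$, and each of their terms converges in
$L^2(\Omega)$ by dominated convergence.
\end{proof}

\subsection{The stochastic heat flow}
\label{sec:shf}

Let $\rho\in\C_0^\infty(\R^2)$ be a radial probability density,
$h_0=\rho*\rho$, and $I_0=\iint h_0(x)\log|x-y|\,h_0(y)\,dxdy$. We write
$\gamma$ for Euler's constant and define, for small $\eps>0$,
\begin{equation}\label{eq:window}
Q^\theta_\eps=b_\eps\,\eps^{-2}h_0(\cdot/\eps),\qquad
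b_\eps=\frac{2\pi}{|\log\eps|}
+\frac{\pi}{|\log\eps|^2}\left(\theta-2\log2+2\gamma+2I_0\right).
\end{equation}
We will quote the following two results. The first one may be taken as
the definition of $\SHF^\theta$.

\begin{theorem}[\cite{Tsai}]\label{thm:tsai}
As $\eps\to0$, $Z^{Q^\theta_\eps}$ converges in law in $\C(\T;\M)$ to
the stochastic heat flow $\SHF^\theta$.
\end{theorem}

\begin{theorem}[\cite{CT,BCT}]\label{thm:ext}
For $s<t$ and $f,g\in\mathcal D$, $\SHF^\theta_{s,t}(f,g)$ tends to zero
in probability, as $\theta\to\infty$.
\end{theorem}


\section{Tightness}
\label{sec:tight}

The goal of this section is the following result.

\begin{proposition}\label{prop:tight}
Let $\{Q_n,\,n\ge1\}$ be admissible covariances with $\eta(Q_n)\to0$ and
$\sup_n\lambda(Q_n)<\infty$. Then, for $n$ large enough, the processes
$Z^{Q_n}$ have continuous versions, and their laws are tight in
$\C(\T;\M)$.
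\end{proposition}

The proof is given at the end of the section, once the uniform estimates
are available. For $\Lambda\ge0$ and $\eta_0\in(0,1]$, we denote by
$\Q(\Lambda,\eta_0)$ the set of smooth covariances such that
$\lambda(Q)\le\Lambda$ and $\eta(Q)\le\eta_0$.

\subsection{Uniform estimates for the correlation functions}

We begin with two particles. The function $\psi$ below absorbs the
singularity of $Q$. What matters is that the coefficient of $1/|x|$ in
the bound for its logarithmic gradient is small.

\begin{lemma}\label{lem:psi}
Let $\Lambda\ge0$ and $\delta\in(0,\frac14]$. There exist
$\eta_0\in(0,1]$ and $K\ge1$ such that, for every
$Q\in\Q(\Lambda,\eta_0)$, there is a smooth function $\psi$ on $\R^2$
satisfying
\begin{equation}\label{eq:psi}
\frac1K\le\psi\le K\left(1+|x|^{-\delta}\right),\qquad
\frac{|\nabla\psi|}{\psi}\le\frac{\delta}{|x|}+K,\qquad
(\Delta+Q)\psi\le K\psi.
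\end{equation}
Moreover, for all $\phi\in H^1(\R^2)$,
\begin{equation}\label{eq:hardy}
\frac12\int_{\R^2}\frac{\phi^2}{|x|}\,dx
\le\int_{\R^2}\left(|\nabla\phi|^2-Q\phi^2+6K^2\phi^2\right)dx.
\end{equation}
\end{lemma}

\begin{proof}
The constants $c,C$ in this proof depend only on $\Lambda$ and $\delta$.
The operator $\Delta+Q-|x|^2$ has compact resolvent. Its top eigenvalue
$E$ is simple, and has a smooth, positive and rapidly decreasing
eigenfunction $\psi_0$, which we normalize by $\psi_0(1,0)=1$. Clearly
$E\le\Lambda$, and the trial function $e^{-|x|^2/2}$ gives $E\ge-2$.

In Fourier variables, the quadratic form of this operator is a positive
multiple of
\[
\iint q(\xi-\xi')\,\F\phi(\xi')\,\overline{\F\phi(\xi)}\,d\xi d\xi'
-\int\left(|\nabla\F\phi|^2+|\xi|^2|\F\phi|^2\right)d\xi.
\]
It does not decrease when $\F\phi$ is replaced by its modulus. Since $E$
is simple and $\F\psi_0(0)>0$, it follows that $\F\psi_0\ge0$.
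Consequently, $r\mapsto\langle p_r,\psi_0\rangle$ is non-increasing.

We have $\Delta\psi_0+V\psi_0=0$, where $V=Q-|x|^2-E$ satisfies
$|V|\le\eta_0|x|^{-2}+19+\Lambda$ for $0<|x|<4$. We choose $\eta_0$ as
in Lemma \ref{lem:gradient}, and we obtain, for $0<|x|,|y|\le2$,
\begin{equation}\label{eq:psi0}
\frac{|\nabla\psi_0(x)|}{\psi_0(x)}\le\frac\delta{|x|}+C,\qquad
\psi_0(y)\le C\,\psi_0(x)\max\Big(\frac{|x|}{|y|},\frac{|y|}{|x|}\Big)^\delta.
\end{equation}
On $\{|y|\ge2\}$ we have $V<0$. There, $\psi_0$ is subharmonic and
vanishes at infinity, so it is bounded by its maximum on $\{|y|=2\}$.
Hence, the second inequality in \eqref{eq:psi0} holds for all $y\ne0$.
We integrate it against $p_{|x|^2}(y)$ and get
\[
C\psi_0(x)\ge\langle p_{|x|^2},\psi_0\rangle\ge\langle p_4,\psi_0\rangle\ge c,
\qquad 0<|x|\le2.
\]
In the last step we used that $\psi_0\ge c$ on $\{1\le|y|\le2\}$, by
\eqref{eq:psi0} and the normalization. For the same reason,
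$\psi_0(x)\le C|x|^{-\delta}$ if $|x|\le2$.

Let $\chi$ be a smooth cut-off with values in $[0,1]$, equal to $1$ on
the unit ball and supported in the ball of radius $2$. Set
$\psi=\chi\psi_0+1-\chi$. In the unit ball,
$(\Delta+Q)\psi=(E+|x|^2)\psi$. Outside of it, $Q$, $\psi$, $1/\psi$,
$\nabla\psi$ and $\Delta\psi$ are bounded by $C$. This proves
\eqref{eq:psi}.

Next, we observe that on $\R^2\setminus\{0\}$
\begin{equation}\label{eq:exp}
\Delta e^{-|x|}=e^{-|x|}\Big(1-\frac1{|x|}\Big)\le2-\frac1{|x|}.
\end{equation}
Therefore, the function $\psi_1=\psi\exp(Ke^{-|x|})$ satisfies
\[
\frac{(\Delta+Q)\psi_1}{\psi_1}\le
K+2K\Big(\frac\delta{|x|}+K\Big)+K^2+K\Big(2-\frac1{|x|}\Big)
\le6K^2-\frac1{2|x|}.
\]
For $\phi\in\C_0^\infty(\R^2\setminus\{0\})$, an integration by parts
gives
$\int(|\nabla\phi|^2+\phi^2\Delta\psi_1/\psi_1)
=\int\psi_1^2|\nabla(\phi/\psi_1)|^2\ge0$, and \eqref{eq:hardy} follows.
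Such functions are dense in $H^1(\R^2)$.
\end{proof}

For $x=(x_1,\dots,x_k)\in(\R^2)^k$, we define the weight
\[
w_k(x):=1+\sum_{i<j}|x_i-x_j|^{-1/2}.
\]

\begin{proposition}\label{prop:moments}
Let $k\ge2$ and $\Lambda\ge0$. There exists $\eta_0\in(0,1]$ with the
following property. For every $f\in\mathcal D$, there is a constant
$C=C(k,\Lambda,T,f)$ such that, for all $Q\in\Q(\Lambda,\eta_0)$, the
solution of \eqref{pam} satisfies
\begin{equation}\label{eq:moments}
\EE\Big[\prod_{i=1}^ku(t,x_i)\Big]\le C\,w_k(x)\prod_{i=1}^ke^{-|x_i|},
\qquad(s,t)\in\T.
\end{equation}
\end{proposition}

\begin{proof}
We may take $s=0$. We will construct a supersolution for $\LL_k$, in
three steps. The letter $e$ denotes a pair $\{i,j\}$, with $i<j$, and
$r_e=|x_i-x_j|$. Gradients and Laplacians are taken in $\R^{2k}$, on the
set where all the $r_e$ are positive. The constants $C_k$ depend on $k$
only.

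\smallskip

\noindent{\it Step 1}: We have $|\nabla r_e|^2=2$ and
$\Delta r_e=2/r_e$. Two different pairs share at most one index, so
$|\nabla r_e\cdot\nabla r_{e'}|\le1$ for $e\ne e'$. Using that
$(r_e+r_{e'})^2\ge4r_er_{e'}$, we find
\begin{equation}\label{eq:key}
\Delta\log(r_e+r_{e'})
=\frac{2}{r_er_{e'}}-\frac{|\nabla(r_e+r_{e'})|^2}{(r_e+r_{e'})^2}
\ge\frac{2}{r_er_{e'}}-\frac{6}{4r_er_{e'}}=\frac1{2r_er_{e'}}.
\end{equation}
Let us introduce the sums
\[
S_1=\sum_e\frac1{r_e},\qquad S_2=\sum_{\{e,e'\}}\frac1{r_er_{e'}},\qquad
S_3=\sum_{\{e,e'\}}\frac1{r_e+r_{e'}},
\]
where $\{e,e'\}$ runs over the sets of two different pairs. They satisfy
\begin{equation}\label{eq:sums}
S_3\le C_kS_1,\qquad S_1S_3\le C_kS_2,\qquad S_3^2\le C_kS_2.
\end{equation}
The first bound is clear. For the second one, note that in each term
$r_e^{-1}(r_{e'}+r_{e''})^{-1}$ at least one of $e',e''$ is different
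from $e$. The third one follows from the other two.

\smallskip

\noindent{\it Step 2}: Let $\delta\in(0,\frac14]$, to be chosen in terms
of $k$, and let $\eta_0$, $K$ and $\psi$ be given by Lemma
\ref{lem:psi}. We define
\[
\Phi(x)=e^{G(x)}\prod_{i<j}\psi(x_i-x_j),
\]
where
\[
G(x)=-\delta\sum_{\{e,e'\}}\log(r_e+r_{e'})+K\sum_e\exp(-r_e)
-\sum_{i=1}^k\sqrt{1+|x_i|^2}.
\]
By \eqref{eq:key}, \eqref{eq:exp} and the convexity of
$\sqrt{1+|\cdot|^2}$,
\[
\frac12\Delta G\le-\frac\delta4S_2-KS_1+C_kK,\qquad
|\nabla G|\le C_k(\delta S_3+K).
\]
Let $b_e\in\R^{2k}$ be the gradient of $\log\psi(x_i-x_j)$, so that
$|b_e|\le\sqrt2\,(\delta/r_e+K)$. The product rule gives
\[
\frac{\LL_k\Phi}{\Phi}=\sum_{i<j}\frac{(\Delta+Q)\psi}{\psi}(x_i-x_j)
+\Big[\sum_{\{e,e'\}}b_e\cdot b_{e'}+\sum_eb_e\cdot\nabla G
+\frac12|\nabla G|^2\Big]+\frac12\Delta G,
\]
where the Laplacian in the first sum is that of $\R^2$. This sum is at
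most $C_kK$, by \eqref{eq:psi}. The bracket contains no term $|b_e|^2$,
and by \eqref{eq:sums} it is at most
$C_k(\delta^2S_2+\delta KS_1+K^2)$. Hence,
\[
\frac{\LL_k\Phi}{\Phi}\le\Big(C_k\delta-\frac14\Big)\delta S_2
+(C_k\delta-1)KS_1+C_kK^2.
\]
We take $\delta$ so small that $C_k\delta\le\frac14$, and we obtain
$\LL_k\Phi\le C_kK^2\Phi$.

\smallskip

\noindent{\it Step 3}: Let $N=\binom k2$. We also require that
$\delta\big(N+\binom N2\big)\le\frac12$. Bounding every $r_e$ from below
by the smallest one, we then deduce from \eqref{eq:psi} that
\[
\Phi(x)\le C\,w_k(x)\prod_{i=1}^ke^{-|x_i|}.
\]
On the other hand, $\psi\ge1/K$, so $\Phi$ is bounded from below on
compact sets, uniformly in $Q$. Thus $f^{\otimes k}\le C\Phi$.

Suppose that the points $x_i$ are distinct, for otherwise
\eqref{eq:moments} is trivial. The Brownian motions in \eqref{eq:FK}
never meet, because points are polar in the plane. By It\^o's formula
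and Step 2, the process
\[
\exp\Big(\sum_{i<j}\int_0^tQ(B^i_r-B^j_r)\,dr-C_kK^2t\Big)\,
\Phi(B^1_t,\dots,B^k_t)
\]
is a non-negative local supermartingale, and hence a supermartingale. So
the right-hand side of \eqref{eq:FK} is bounded by
$Ce^{C_kK^2T}\Phi(x)$, which proves \eqref{eq:moments}.
\end{proof}

\subsection{Uniform estimates for the increments}

From now on, $\Lambda$ is fixed and $\eta_0$ is the number given by
Proposition \ref{prop:moments} for $k=6$. Integrating
\eqref{eq:moments}, we see that
\begin{equation}\label{eq:mass}
\|\langle u(t),1\rangle\|_{L^6(\Omega)}\le C,
\end{equation}
uniformly in $(s,t)\in\T$ and $Q\in\Q(\Lambda,\eta_0)$. In the next
statement we allow random test functions, which will be needed in
Section \ref{sec:limit}.

\begin{proposition}\label{prop:increment}
Let $Q\in\Q(\Lambda,\eta_0)$, $f\in\mathcal D$, and let $u$ solve
\eqref{pam}. Let $s\le t<t+\tau\le T$, with $\tau\le1$. Let $v\ge0$ be a
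random field on $\R^2$ which is bounded and continuous in $L^6(\Omega)$,
independent of the noise up to time $t+\tau$, and such that
$\EE\big[\prod_{i=1}^6v(x_i)\big]\le C_0w_6(x)$. Then,
\[
\big\|\langle u(t+\tau)-P_\tau u(t),v\rangle\big\|_{L^6(\Omega)}
\le C\tau^{2/5},
\]
where $C$ depends only on $\Lambda$, $T$, $f$ and $C_0$.
\end{proposition}

\begin{proof}
We include $v$ in the initial $\sigma$-field and set
$V(r)=P_{t+\tau-r}v$. By the mild form of the equation, the variable to
be estimated is
\[
D=\int_t^{t+\tau}\int_{\R^2}u(r,x)V(r,x)\,W^Q(dr,dx).
\]
Let $\ell=\sqrt\tau$. Take a smooth partition of unity
$\{\chi_c,\,c\in\ell\mathbb Z^2\}$ such that $\chi_c\ge0$ is supported
in the ball $U_c$ of center $c$ and radius $2\ell$, and
$|\nabla^j\chi_c|\le C\ell^{-j}$ for $j=1,2$. Then $D=\sum_cM_c$, where
$M_c$ is the same integral with the extra factor $\chi_c(x)$. We write
$[M_c,M_{c'}]$ for the covariation, on $[t,t+\tau]$, of the
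corresponding martingales.

\smallskip

\noindent{\it Step 1}: We first bound local masses. By \eqref{eq:heat},
$\EE\big[\prod_iP_{r'}v(x_i)\big]\le Cw_6(x)$ for all $r'\ge0$. Using
independence and Proposition \ref{prop:moments}, we get, for
$r\in[t,t+\tau]$,
\[
\EE\Big[\Big(\int_{U_c}u(r,x)P_{r'}v(x)\,dx\Big)^6\Big]
\le Ce^{-6|c|}\int_{U_c^6}w_6(x)^2dx\le Ce^{-6|c|}\ell^{11}.
\]
That is, with $a_c:=e^{-|c|}\ell^{11/6}$,
\begin{equation}\label{eq:local}
\Big\|\int_{U_c}u(r,x)P_{r'}v(x)\,dx\Big\|_{L^6(\Omega)}\le Ca_c.
\end{equation}

\smallskip

\noindent{\it Step 2}: We estimate $M_c$ through the equation itself.
The weak form of \eqref{pam}, with test function $\chi_cV$, reads
\[
M_c=\langle u(t+\tau),\chi_cv\rangle-\langle u(t),\chi_cV(t)\rangle
-\int_t^{t+\tau}\Big\langle u(r),\tfrac12V(r)\Delta\chi_c
+\nabla V(r)\cdot\nabla\chi_c\Big\rangle dr.
\]
By \eqref{eq:heat},
$|\nabla V(r)|\le C(t+\tau-r)^{-1/2}P_{2(t+\tau-r)}v$. Thus,
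\eqref{eq:local} implies that
\[
\|M_c\|_{L^6(\Omega)}\le Ca_c\left(1+\tau\ell^{-2}+\tau^{1/2}\ell^{-1}\right)
\le Ca_c.
\]
The Burkholder--Davis--Gundy and Doob inequalities now give
$\|[M_c,M_c]\|_{L^3(\Omega)}\le Ca_c^2$.

\smallskip

\noindent{\it Step 3}: We claim that, for all $c$ and $c'$,
\begin{equation}\label{eq:bracket}
\big\|[M_c,M_{c'}]\big\|_{L^3(\Omega)}\le
C\,a_ca_{c'}\,\ell^2\Big(1+\frac1{(\ell+|c-c'|)^2}\Big).
\end{equation}
If $|c-c'|\le8\ell$, this follows from Step 2 and the Kunita--Watanabe
inequality. Otherwise, $\eta(Q)\le1$ implies that
$|Q(x-y)|\le1+4|c-c'|^{-2}$ on $U_c\times U_{c'}$. We insert this bound
in
\[
[M_c,M_{c'}]=\int_t^{t+\tau}\iint(\chi_cuV)(r,x)\,(\chi_{c'}uV)(r,y)\,
Q(x-y)\,dxdy\,dr,
\]
and \eqref{eq:bracket} follows from \eqref{eq:local}. Finally,
\[
\sum_{c,c'}e^{-|c|-|c'|}\Big(1+\frac1{(\ell+|c-c'|)^2}\Big)
\le C\ell^{-4}\log\frac2\ell.
\]
One more application of the Burkholder--Davis--Gundy inequality yields
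\[
\|D\|^2_{L^6(\Omega)}\le C\ell^{\frac{11}3+2-4}\log\frac2\ell
=C\tau^{5/6}\log\frac2{\sqrt\tau}\le C\tau^{4/5}.\qedhere
\]
\end{proof}

\smallskip

\noindent{\it Proof of Proposition \ref{prop:tight}}. Let
$\Lambda=\sup_n\lambda(Q_n)$, $f,g\in\mathcal D$, and suppose first that
$Q\in\Q(\Lambda,\eta_0)$. We write
\[
Z^Q_{s,t+\tau}(f,g)-Z^Q_{s,t}(f,g)
=\langle u(t+\tau)-P_\tau u(t),g\rangle+\langle u(t),P_\tau g-g\rangle.
\]
To the first term we apply Proposition \ref{prop:increment}, with $v=g$.
To the second one we apply \eqref{eq:mass} and the bound
$\|P_\tau g-g\|_\infty\le C\tau$. Increments in $s$ are treated by
reversing time. Hence,
\begin{equation}\label{eq:holder}
\EE\left[\big|Z^Q_{s',t'}(f,g)-Z^Q_{s,t}(f,g)\big|^6\right]
\le C\left(|s'-s|+|t'-t|\right)^{12/5},
\end{equation}
with $C$ independent of $Q$. By Proposition \ref{prop:approx} and
Fatou's lemma, \eqref{eq:holder} also holds for $Q=Q_n$, as soon as
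$\eta(Q_n)<\eta_0$. Since $Z^{Q_n}_{0,0}(f,g)=\langle f,g\rangle$, we
conclude by Theorem \ref{thm:kolmogorov}. \qed


\section{Identification of the limit}
\label{sec:limit}

We will show that two sequences of covariances with the same $\lambda$
cannot be distinguished in the limit. Theorem \ref{thm:main} will follow
by taking \eqref{eq:window} as one of them.

\begin{theorem}\label{thm:compare}
Let $\{Q_n\}$ and $\{Q_n'\}$ be admissible covariances such that
$\eta(Q_n)$ and $\eta(Q'_n)$ tend to zero, while $\lambda(Q_n)$ and
$\lambda(Q'_n)$ tend to the same $\lambda\in[0,\infty)$. Let
$(s_i,t_i)\in\T$ and $f_i,g_i\in\mathcal D$, for $i=1,\dots,m$, and set
$Y^Q=\big(Z^Q_{s_i,t_i}(f_i,g_i)\big)_{i\le m}$. Then, for every
$F\in\C_b^3(\R^m)$,
\[
\lim_{n\to\infty}\left(\EE\big[F(Y^{Q_n})\big]-\EE\big[F(Y^{Q'_n})\big]\right)=0.
\]
\end{theorem}

Before proving it, we deal with the second moments. The limit obtained
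below corresponds to a point interaction in the sense of \cite{AGHH},
but we will not need its explicit form.

\begin{lemma}\label{lem:twobody}
Let $\{Q_n\}$ be smooth covariances with $\eta(Q_n)\to0$ and
$\lambda(Q_n)\to\lambda<\infty$. For each $t\ge0$, $K^{Q_n}_t$ converges
in operator norm on $L^2(\R^4)$, and the limit depends only on $t$ and
$\lambda$.
\end{lemma}

\begin{proof}
We may assume that $\lambda(Q_n)\le\lambda+1$ and that \eqref{eq:hardy}
holds, with the same $K$, for all the $Q_n$ and for $Q=0$. Set
$z=\lambda+2$ and consider the operators
\[
R_n=(z-\Delta-Q_n)^{-1},\qquad R=(z-\Delta)^{-1}
\]
on $L^2(\R^2)$, whose norms are at most $1$. Let $\mathsf G$ be the
fundamental solution of $z-\Delta$, normalized by $\|\mathsf G\|_2=1$,
and let $\Pi$ be the orthogonal projection on its span.

\smallskip

\noindent{\it Step 1}: We show that $\|(1-\Pi)(R_n-R)\|\to0$. Let
$\|\phi_n\|_2\le1$ and $y_n=(R_n-R)\phi_n$. It suffices to check that
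$\{y_n\}$ is relatively compact in $L^2(\R^2)$ and that its limit points
are multiples of $\mathsf G$.

By \eqref{eq:hardy}, applied to $R_n\phi_n$ and to $R\phi_n$, we have
$\int_{|x|\le r}y_n^2\le Cr$ for all $r>0$. Let $\zeta$ be a smooth
function which vanishes near the origin and equals $1$ for $|x|\ge r$.
Since $(z-\Delta)y_n=Q_nR_n\phi_n$, it holds that
\[
\zeta y_n=R\big(\zeta Q_nR_n\phi_n\big)
+R\big(y_n\Delta\zeta-2\,\mathrm{div}(y_n\nabla\zeta)\big).
\]
The first term tends to zero, because $\zeta Q_n\to0$ uniformly. The
second one is the image of $y_n$ under a fixed compact operator, because
$\nabla\zeta$ has compact support. As $r$ is arbitrary, $\{y_n\}$ is
relatively compact.

If $y$ is a limit point, then $(z-\Delta)y$ is supported at the origin
and belongs to $H^{-2}(\R^2)$. The only such distributions are the
multiples of $\delta_0$. So $y$ is a multiple of $\mathsf G$.

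\smallskip

\noindent{\it Step 2}: Since $R_n-R$ is self-adjoint, Step 1 implies
that $\|R_n-R-\kappa_n\Pi\|\to0$, for a bounded real sequence
$\{\kappa_n\}$. Let $\kappa$ be one of its limit points. The operator
$R+\kappa\Pi$ preserves positivity, because each $R_n$ does. For a
non-zero $\phi\in\mathcal D$, the function $R\phi$ is bounded, whereas
$\Pi\phi$ tends to $+\infty$ at the origin. This forces $\kappa\ge0$.
Moreover,
\begin{equation}\label{eq:kappa}
\|R+\kappa\Pi\|=\lim_{n\to\infty}\frac1{z-\lambda(Q_n)}=\frac1{z-\lambda}.
\end{equation}
Now, the function
$\nu\mapsto\langle\mathsf G,(\nu-R)^{-1}\mathsf G\rangle$ decreases
strictly from $+\infty$ to $0$ on $(1/z,\infty)$. It diverges at $1/z$
because $|\xi|^{-2}$ is not locally integrable in the plane. Hence, for
$\kappa>0$, the norm of $R+\kappa\Pi$ is the unique eigenvalue
$\nu>1/z$, which is determined by
$\kappa\langle\mathsf G,(\nu-R)^{-1}\mathsf G\rangle=1$. For $\kappa=0$,
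the norm is $1/z$. So the left-hand side of \eqref{eq:kappa} is strictly
increasing in $\kappa\ge0$, and $\kappa$ is determined by $\lambda$.

We have proved that $R_n$ converges in norm to an operator which depends
only on $\lambda$. For $t>0$, the same is true of $e^{t(\Delta+Q_n)}$,
which is obtained by applying to $R_n$ the function
$\nu\mapsto e^{t(z-1/\nu)}$, continuous on $[0,1]$. The lemma follows
from the tensor product formula for $K^Q_t$.
\end{proof}

\smallskip

\noindent{\it Proof of Theorem \ref{thm:compare}}. By Proposition
\ref{prop:approx}, we can replace $Q_n$ and $Q_n'$ by smooth
covariances, preserving the hypotheses and changing $Y^{Q_n}$ and
$Y^{Q'_n}$ by at most $1/n$ in $L^2(\Omega)$. So we assume that all of
them belong to $\Q(\Lambda,\eta_0)$, with $\Lambda=\lambda+1$. There are
three steps.

\smallskip

\noindent{\it Step 1}: Fix a partition $0=r_0<\dots<r_N=T$, of mesh at
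most $1$, which contains all the $s_i$ and $t_i$. Let $Y^{(k)}$ be the
vector obtained when, in \eqref{eq:spectral}, we use the density $q_n$
up to time $r_k$ and the density $q'_n$ afterwards. Thus
$Y^{(N)}=Y^{Q_n}$ and $Y^{(0)}=Y^{Q'_n}$.

We compare $Y^{(k+1)}$ with $Y^{(k)}$. Let $J=[r_k,r_{k+1}]$,
$\tau=r_{k+1}-r_k$, and let $\mathcal G$ be the $\sigma$-field generated
by $\tilde W$ outside of $J$. We put
\[
\bar Z(\phi,\phi')=Z^{Q_n}_{r_k,r_{k+1}}(\phi,\phi')
-\langle P_\tau\phi,\phi'\rangle,
\]
and we define $\bar Z'$ in the same way from $Q_n'$. If
$J\subset[s_i,t_i]$, let $u_i$ be the solution at time $r_k$, with
covariance $Q_n$, which starts from $f_i$ at time $s_i$. Let $v_i$ be
the backward solution at time $r_{k+1}$, with covariance $Q'_n$, which
starts from $g_i$ at time $t_i$. Set
\[
D_i=\bar Z(u_i,v_i),\qquad D'_i=\bar Z'(u_i,v_i).
\]
For the remaining indices, set $D_i=D'_i=0$. Then
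\[
Y^{(k+1)}=Y^\circ+D,\qquad Y^{(k)}=Y^\circ+D',
\]
where $Y^\circ$ is the vector obtained by turning the noise off during
$J$. It is $\mathcal G$-measurable, and
$\EE[D|\mathcal G]=\EE[D'|\mathcal G]=0$. By Taylor's formula at
$Y^\circ$,
\begin{align}
\left|\EE\big[F(Y^{(k+1)})-F(Y^{(k)})\big]\right|
&\le C\sum_{i,j}\EE\Big[\big|\EE[D_iD_j-D'_iD'_j\,|\,\mathcal G]\big|\Big]
\nonumber\\
&\quad+C\sum_i\EE\big[|D_i|^3+|D'_i|^3\big].\label{eq:taylor}
\end{align}

\smallskip

\noindent{\it Step 2}: We bound the second sum in \eqref{eq:taylor}. The
field $v_i$ is independent of the noise up to time $r_{k+1}$. By time
reversal and Proposition \ref{prop:moments}, it fulfills the hypotheses
of Proposition \ref{prop:increment}, with a uniform constant $C_0$.
Therefore $\|D_i\|_{L^6(\Omega)}\le C\tau^{2/5}$. For $D'_i$, we apply
the same proposition backwards in time: the solution is now the one with
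covariance $Q'_n$ started from $g_i$, and the test function is $u_i$. We
obtain
\begin{equation}\label{eq:third}
\|D_i\|_{L^6(\Omega)}+\|D'_i\|_{L^6(\Omega)}\le C\tau^{2/5},
\end{equation}
with $C$ independent of $n$ and of the partition. So the second sum is
at most $C\tau^{6/5}$.

\smallskip

\noindent{\it Step 3}: We prove that the first sum in \eqref{eq:taylor}
tends to zero as $n\to\infty$. Since $u_i$ and $v_i$ need not be bounded
in $L^2(\R^2)$ uniformly in $n$, we smooth them. For $\sigma>0$, let
\[
D^\sigma_i=\bar Z(P_\sigma u_i,P_\sigma v_i),\qquad
D'^{\sigma}_i=\bar Z'(P_\sigma u_i,P_\sigma v_i).
\]
If $\phi$ and $\phi'$ are random functions, independent of each other
and of the noise in $J$, then \eqref{eq:second} gives
\begin{align*}
\EE\big[\bar Z(\phi,\phi')^2\big]
&=\big\langle\EE[\phi\otimes\phi],
(K^{Q_n}_\tau-P_\tau\otimes P_\tau)\,\EE[\phi'\otimes\phi']\big\rangle\\
&\le C\,\big\|\EE[\phi\otimes\phi]\big\|_2\,\big\|\EE[\phi'\otimes\phi']\big\|_2.
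\end{align*}
We apply this bound to both terms of
\[
D_i-D_i^\sigma=\bar Z\big((1-P_\sigma)u_i,v_i\big)
+\bar Z\big(P_\sigma u_i,(1-P_\sigma)v_i\big).
\]
By Lemma \ref{lem:twobody}, the functions
$\EE[u_i\otimes u_i]=K^{Q_n}_{r_k-s_i}(f_i\otimes f_i)$ converge in
$L^2(\R^4)$ as $n\to\infty$, and so do the functions
$\EE[v_i\otimes v_i]$. The operators $(1-P_\sigma)\otimes(1-P_\sigma)$
tend to zero uniformly on compact subsets of $L^2(\R^4)$. The same
reasoning applies to $\bar Z'$, and hence
\begin{equation}\label{eq:smoothing}
\lim_{\sigma\to0}\ \sup_n\left(\|D_i-D^\sigma_i\|_{L^2(\Omega)}
+\|D'_i-D'^{\sigma}_i\|_{L^2(\Omega)}\right)=0.
\end{equation}
On the other hand, again by \eqref{eq:second},
\[
\big|\EE[D^\sigma_iD^\sigma_j-D'^{\sigma}_iD'^{\sigma}_j\,|\,\mathcal G]\big|
\le\big\|K^{Q_n}_\tau-K^{Q'_n}_\tau\big\|\,
\|P_\sigma u_i\|_2\|P_\sigma u_j\|_2\|P_\sigma v_i\|_2\|P_\sigma v_j\|_2.
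\]
We have $\|P_\sigma\phi\|_2\le C\sigma^{-1/2}\|\phi\|_1$. By
\eqref{eq:mass}, the expectation of the right-hand side is at most
$C\sigma^{-2}\|K^{Q_n}_\tau-K^{Q'_n}_\tau\|$, which tends to zero as
$n\to\infty$ by Lemma \ref{lem:twobody}. In view of \eqref{eq:third},
\eqref{eq:smoothing} and the Cauchy--Schwarz inequality, our claim
follows by letting $n\to\infty$ and then $\sigma\to0$.

\smallskip

We now add up \eqref{eq:taylor} over the finitely many values of $k$,
and we arrive at
\[
\limsup_{n\to\infty}\left|\EE\big[F(Y^{Q_n})\big]-\EE\big[F(Y^{Q'_n})\big]\right|
\le C\sum_{k}(r_{k+1}-r_k)^{6/5}\le CT\max_k(r_{k+1}-r_k)^{1/5}.
\]
The mesh of the partition can be taken arbitrarily small. \qed

\medskip

\noindent{\it Proof of Theorem \ref{thm:main}}. Part (b) follows from
Proposition \ref{prop:tight} and Theorem \ref{thm:compare} with
$Q'_n=0$.

For part (a), we take $Q'_n=Q^\theta_{\eps_n}$, with $\eps_n\to0$, and
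we use Theorem \ref{thm:tsai} as well. Since
$\eta(Q^\theta_\eps)\le Cb_\eps\to0$, we only have to verify that
$\lambda(Q^\theta_\eps)\to e^\theta$. Write $b=b_\eps$, and let $\phi$
be the radial solution of $\Delta\phi+bh_0\phi=0$ with $\phi(0)=1$. On a
ball containing the support of $h_0$, we have $\phi=1+O(b)$. For some
constant $c$,
\[
\phi(x)=c-\frac b{2\pi}\int_{\R^2}\log|x-y|\,h_0(y)\phi(y)\,dy.
\]
Let $m_0=\int h_0\phi=1+O(b)$. Integrating the last identity against
$h_0$, we get $c=m_0+\frac b{2\pi}I_0+O(b^2)$. Outside the ball,
$\phi(x)=c-\frac{bm_0}{2\pi}\log|x|$. So the first zero $\varrho$ of
$\phi$ satisfies $\log\varrho=2\pi/b+I_0+O(b)$. The first zero for the
potential $Q^\theta_\eps$ is $\eps\varrho$, which tends to
$2e^{-\gamma-\theta/2}$ by \eqref{eq:window}. Lemma \ref{lem:radial}
then gives $\lambda(Q^\theta_\eps)\to e^\theta$.

It remains to prove (c). Fix $\theta\in\R$. The function
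$c\mapsto\lambda(cQ_n)$ is continuous and vanishes at $0$. Hence, for
large $n$, there is $c_n\in(0,1)$ such that $\lambda(c_nQ_n)=e^\theta$.
We write $\tilde W=\sqrt{c_n}\,\tilde W^1+\sqrt{1-c_n}\,\tilde W^2$,
with independent copies $\tilde W^1$ and $\tilde W^2$ of $\tilde W$.
Conditioning on $\tilde W^1$ turns the $m$-th term of \eqref{eq:chaos}
into $c_n^{m/2}$ times the same integral with respect to $\tilde W^1$.
Thus, $\EE[Z^{Q_n}_{s,t}(f,g)|\tilde W^1]$ has the law of
$Z^{c_nQ_n}_{s,t}(f,g)$. By Jensen's inequality and part (a), for
$f,g\in\mathcal D$,
\[
\limsup_{n\to\infty}\EE\left[1\wedge Z^{Q_n}_{s,t}(f,g)\right]
\le\lim_{n\to\infty}\EE\left[1\wedge Z^{c_nQ_n}_{s,t}(f,g)\right]
=\EE\left[1\wedge\SHF^\theta_{s,t}(f,g)\right].
\]
We let $\theta\to\infty$ and apply Theorem \ref{thm:ext}. \qed

\begin{remark}
In Theorem \ref{thm:compare}, the sequence $\{Q'_n\}$ can be any
subsequence of $\{Q_n\}$. Together with Proposition \ref{prop:tight},
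this already shows that $Z^{Q_n}$ converges in law and that the limit
depends only on $\lambda$. Theorem \ref{thm:tsai} is used only to
recognize this limit as $\SHF^\theta$.
\end{remark}


\section{Critical windows}
\label{sec:windows}

In order to deduce the corollaries, we have to locate the coupling
constants for which $\lambda(Q)$ is of order one.

\medskip

\noindent{\it Proof of Corollary \ref{cor:frac}}. Set
$\kappa=H-\frac12$. The covariance of $\beta_HW^H$ is the Riesz kernel
\[
Q_H(x)=\beta_H^2\,c_\kappa|x|^{2\kappa-2},\qquad
c_\kappa=\frac{\Gamma(1-\kappa)}{4^\kappa\pi\,\Gamma(\kappa)}.
\]
It is admissible, and $\eta(Q_H)=\beta_H^2c_\kappa\to0$. The regular
radial solution of $\Delta\phi+Q_H\phi=0$ is
$\phi(r)=J_0\big(\beta_H\sqrt{c_\kappa}\,r^\kappa/\kappa\big)$. Suppose
first that $\theta_H=0$. Then the first zero $\varrho$ of $\phi$
satisfies
\[
\varrho^{-2}=\Big(\frac{\beta_H^2c_\kappa}{\kappa^2j_0^2}\Big)^{1/\kappa}
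=\frac14\Big(\frac{\Gamma(1-\kappa)}{\Gamma(1+\kappa)}\Big)^{1/\kappa}
\longrightarrow\frac{e^{2\gamma}}4,
\]
and Lemma \ref{lem:radial} gives $\lambda(Q_H)\to1$. By
\eqref{eq:scaling}, multiplying $Q_H$ by $e^{\theta_H\kappa}$ multiplies
$\lambda(Q_H)$ by $e^{\theta_H}$. So, in general,
$\lambda(Q_H)=e^{\theta_H}(1+o(1))$, and Theorem \ref{thm:main} applies.
\qed

\medskip

\noindent{\it Proof of Corollary \ref{cor:fixed}}. In both cases $h$ is
bounded and square integrable, so it has a spectral density and is
admissible.

\smallskip

\noindent{\it Step 1}: We check that $\lambda(bh)>0$ for all $b>0$. Let
$\phi(x)=e^{-|x|^2}$, so that $\int h\phi>0$, and let
\[
\chi_A(x)=\frac1{\log A}\int_A^{A^2}e^{-|x|^2/r}\,\frac{dr}r.
\]
As $A\to\infty$, we have $\chi_A\to1$ boundedly and
$\|\nabla\chi_A\|_2^2=O(1/\log A)$. The integral of $h$ against a
mixture of centered Gaussians is non-negative. Hence, for $c>0$,
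\[
\liminf_{A\to\infty}\int\left(bh\,(\chi_A+c\phi)^2
-|\nabla(\chi_A+c\phi)|^2\right)\ge2bc\int h\phi-c^2\|\nabla\phi\|_2^2,
\]
which is positive for small $c$. The function $b\mapsto\lambda(bh)$ is
convex and vanishes at $0$, so it is an increasing bijection of
$[0,\infty)$. It follows that $\beta_\eps$ is well defined and tends to
zero. By \eqref{eq:scaling}, the covariance
$Q_\eps=\beta_\eps^2\eps^{-2}h(\cdot/\eps)$ has
$\lambda(Q_\eps)=e^\theta$. Furthermore,
\begin{equation}\label{eq:etaeps}
\eta(Q_\eps)=\beta_\eps^2\sup_y\ \min(\eps^{-2},|y|^2)\,|h(y)|\le
\begin{cases}
C\beta_\eps^2,&\text{in case (i)},\\
C\beta_\eps^2\left(1+|\log\eps|^a\right),&\text{in case (ii)}.
\end{cases}
\end{equation}
This settles case (i). In case (ii), it suffices to prove
\eqref{eq:betac}.

\smallskip

\noindent{\it Step 2}: Let $\hat\beta$ be the right-hand side of
\eqref{eq:betac}. For $b>0$, define $L$ by $b=\hat\beta^2L^{-a-2}$. We
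will show that
\begin{equation}\label{eq:loglambda}
\log\lambda(bh)=-2L\,(1+o(1)),\qquad\text{as }b\to0.
\end{equation}
With $b=\beta_\eps^2$, this gives $L\sim|\log\eps|$, which is
\eqref{eq:betac}. The argument does not use positive definiteness, and
$\lambda$ is monotone in the potential. So, after bounding $h$ by its
minimum and its maximum on each circle, we may assume that $h$ is
radial.

Let $\phi$ be the regular radial solution for the potential $bh$, and
set $y(s)=\phi(e^{Ls})$. By \eqref{eq:volterra} below,
\[
y(s)=1-\int_{-\infty}^s(s-s')\,y(s')\,m_L(s')\,ds',\qquad
m_L(s)=\hat\beta^2L^{-a}e^{2Ls}h(e^{Ls}).
\]
Let $S>0$. Then $m_L$ converges to $\hat\beta^2s^a1_{\{s>0\}}$ in
$L^1((-\infty,S],(1+|s|)ds)$. Indeed, the region $s\le1/L$ contributes
$O(L^{-a-1})$, and on its complement $|m_L(s)|\le Cs^a$, so that
dominated convergence applies. By Gr\"onwall's lemma, $y$ converges
uniformly on $(-\infty,S]$ to the $\C^1$ function which equals $1$ for
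$s\le0$ and solves $y''+\hat\beta^2s^ay=0$ for $s>0$. With
$\nu=1/(a+2)$, the latter is a positive multiple of
\[
\sqrt s\,J_{-\nu}\big(2\nu\hat\beta\,s^{1/(2\nu)}\big),\qquad s>0.
\]
Since $2\nu\hat\beta=j_{-\nu}$, its first zero is $s=1$, and it changes
sign there. Thus, the first zero of $\phi$ is $\varrho=e^{L(1+o(1))}$.

For the potential $b\varrho^2h(\varrho\,\cdot)$, the first zero is $1$
and, as in \eqref{eq:etaeps}, $\eta\le Cb(1+L^a)\to0$. Lemma
\ref{lem:radial} and \eqref{eq:scaling} yield
$\varrho^2\lambda(bh)\to4e^{-2\gamma}$, which proves
\eqref{eq:loglambda}. \qed


\appendix

\section{Auxiliary results}

The potentials in the next two lemmas are real and locally bounded away
from the origin, and they need not be covariances. Solutions are
understood in $W^{2,p}_{\rm loc}$, for all finite $p$. The first lemma
is a consequence of Liouville's theorem on the punctured plane.

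\begin{lemma}\label{lem:gradient}
Let $\delta,C_0>0$. There exist $\eta_0\in(0,1]$ and $C>0$ with the
following property. Suppose that $\psi>0$ solves $\Delta\psi+V\psi=0$ on
$\{0<|x|<4\}\subset\R^2$, where $|V(x)|\le\eta_0|x|^{-2}+C_0$. Then, for
$0<|x|,|y|\le2$,
\[
\frac{|\nabla\psi(x)|}{\psi(x)}\le\frac\delta{|x|}+C,\qquad
\psi(y)\le C\,\psi(x)\max\Big(\frac{|x|}{|y|},\frac{|y|}{|x|}\Big)^\delta.
\]
\end{lemma}

\begin{proof}
We claim that there exist $\eta_0,r_0\in(0,1]$ such that
$|x|\,|\nabla\psi(x)|\le\delta\psi(x)$ whenever $0<|x|\le r_0$. If not,
we find solutions $\psi_n$, with potentials
$|V_n|\le n^{-1}|x|^{-2}+C_0$, and points $x_n\to0$ at which this
inequality fails. The functions
$\tilde\psi_n(y)=\psi_n(|x_n|y)/\psi_n(x_n)$ solve equations whose
potentials are bounded by $n^{-1}|y|^{-2}+C_0|x_n|^2$, on domains that
exhaust $\R^2\setminus\{0\}$. Each of them equals $1$ at a point of the
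unit circle where its gradient has norm greater than $\delta$.

By Harnack's inequality and the interior $W^{2,p}$ estimates
\cite[Thms. 8.20 and 9.11]{GT}, a subsequence converges in
$\C^1_{\rm loc}$ to a positive harmonic function on
$\R^2\setminus\{0\}$. Composed with the complex exponential, this limit
is a positive harmonic function on the whole plane, so it is constant.
This contradiction proves the claim.

For $r_0\le|x|\le2$, the same two results bound $|\nabla\psi|/\psi$ by a
constant. This gives the first inequality. The second one follows by
integrating it along a radial segment and an arc of a circle.
\end{proof}

Let $V$ be a radial potential which satisfies \eqref{eq:adm}. By the
{\it regular radial solution} for $V$ we mean the solution of
$\Delta\phi+V\phi=0$ determined by
\begin{equation}\label{eq:volterra}
\phi(r)=1-\int_0^r\log(r/r')\,V(r')\phi(r')\,r'dr'.
\end{equation}
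By Sturm's oscillation theorem, $\lambda(V)>z$ if and only if the
regular radial solution for $V-z$ has a zero in $(0,\infty)$. The next
lemma is a version of the classical relation between binding energy and
scattering length in the plane.

\begin{lemma}\label{lem:radial}
Let $\{V_n\}$ be radial potentials, each of which satisfies
\eqref{eq:adm}, with $\eta(V_n)\to0$. Suppose that the first zero
$\varrho_n$ of the regular radial solution for $V_n$ converges to
$\varrho\in(0,\infty)$. Then
$\lambda(V_n)\to4e^{-2\gamma}\varrho^{-2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:scaling}, we can assume that $\varrho=5$. Fix $z>0$, and
let $\phi_n$ and $\phi_{n,z}$ be the regular radial solutions for $V_n$
and $V_n-z$. We multiply both of them by the positive constant for which
$\varrho_n\phi_n'(\varrho_n)=-1$. Since $V_n\to0$ locally uniformly on
$(0,\infty)$, we have $\phi_n(r)\to\log(\varrho/r)$ in
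$\C^1_{\rm loc}(0,\infty)$.

On $(0,2]$, the ratio $y_n=\phi_{n,z}/\phi_n$ solves
\[
y_n(r)=1+z\int_0^r\frac{1}{r'\phi_n(r')^2}
\int_0^{r'}\phi_n(r'')^2\,y_n(r'')\,r''dr''\,dr'.
\]
Lemma \ref{lem:gradient}, with $\delta=\frac12$, gives
$r''\phi_n(r'')^2\le Cr'\phi_n(r')^2$ for $r''\le r'\le2$ and large $n$.
By iteration, $1\le y_n(r)\le1+Cr^2$ on $(0,2]$. In particular,
$\phi_{n,z}$ is positive on $(0,2]$ and uniformly bounded on $[1,2]$. As
these functions solve linear differential equations with locally
uniformly bounded coefficients, they form a relatively compact set in
$\C^1_{\rm loc}(0,\infty)$.

Any limit point is a radial solution of $\Delta\phi=z\phi$ which equals
$\log(\varrho/r)+o(1)$ as $r\to0$. The modified Bessel functions satisfy
$\mathrm K_0(r)=\log(2/r)-\gamma+o(1)$ and $\mathrm I_0(0)=1$. Therefore,
\[
\phi_{n,z}(r)\longrightarrow\mathrm K_0(\sqrt z\,r)+c\,\mathrm I_0(\sqrt z\,r),
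\qquad c=\log\left(\tfrac12e^\gamma\varrho\sqrt z\right).
\]
If $z<4e^{-2\gamma}\varrho^{-2}$, then $c<0$ and the limit takes
negative values. So $\lambda(V_n)>z$ for large $n$. If
$z>4e^{-2\gamma}\varrho^{-2}$, then $c>0$, so the limit is positive and
has a positive derivative at some $r_1\ge2$. For large $n$, $\phi_{n,z}$
is positive on $(0,r_1]$, $\phi'_{n,z}(r_1)>0$, and $V_n<z$ on
$[r_1,\infty)$. The equation then shows that $\phi_{n,z}$ keeps
increasing after $r_1$. It has no zero, and thus $\lambda(V_n)\le z$.
\end{proof}

We close with the Kolmogorov--Chentsov criterion for two parameters (see
\cite[Thms. 1.4.1 and 1.4.7]{Kunita}). The version on $\T$ is obtained
from the one on a square by considering $X(s\wedge t,t)$.

\begin{theorem}\label{thm:kolmogorov}
Let $\{X_n\}$ be real random fields on $\T$. Assume that there exist
$p>1$, $\beta>2$ and $C>0$ such that, for all $n$ and all
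$(s,t),(s',t')\in\T$,
\[
\EE\left[|X_n(0,0)|^p\right]\le C,\qquad
\EE\left[|X_n(s',t')-X_n(s,t)|^p\right]\le C\left(|s'-s|+|t'-t|\right)^\beta.
\]
Then the $X_n$ have continuous versions, whose laws are tight in
$\C(\T)$.
\end{theorem}


\end{document}
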